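\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\let\L\relax
\newcommand{\L}{\mathrm{L}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\QWEP}{\mathrm{QWEP}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ot}{\otimes}
\newcommand{\otvn}{\mathbin{\overline{\otimes}}}
\newcommand{\co}{\colon}
\newcommand{\epsi}{\varepsilon}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mm}[1]{[\![#1]\!]}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
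\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Isomorphic embeddings of noncommutative $\L^p$-spaces\\ and embeddings of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $1 \leq p<\infty$ and $p \neq 2$. For $\mathrm{II}_1$ factors $M$ and $N$ with separable preduals, we prove that the Banach space $\L^p(M)$ embeds isomorphically into $\ell^p(\L^p(N))$ if and only if $M$ or $M^\op$ is a subfactor of an amplification of $N$. This classifies the spaces $\ell^p(\L^p(M))$ up to isomorphism, and the spaces $\L^p(M)$ themselves for McDuff factors and free group factors. In particular, $\L^p(\VN(\F_2))$ does not embed into the $\L^p$-space of the hyperfinite $\mathrm{II}_1$ factor. We also show that a semifinite von Neumann algebra has $\QWEP$ if and only if its $\L^p$-space is crudely finitely representable in the Schatten space $S^p$. The main ingredient is an averaging procedure along a random walk on the unitary group, which turns a linear embedding into a Jordan homomorphism and requires no amenability.
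\end{abstract}

\tableofcontents

\section{Introduction}

Two classes of von Neumann algebras govern much of the theory of noncommutative $\L^p$-spaces. Approximately finite-dimensional algebras carry Pisier's vector-valued $\L^p$-spaces \cite{Pis1}, and Arhancet and Kriegler \cite{ArK} proved that the regular norm and the decomposable norm coincide over them. Algebras with Kirchberg's property $\QWEP$ are the setting of Junge's Fubini theorem \cite{Jun2}, on which the projections onto multipliers of \cite[Section 4]{ArK} depend. Approximate finite-dimensionality can be recognized by means of decomposable maps, on the algebra \cite{Haa1} or on its $\L^p$-space \cite{JuR2}, although the most direct $\L^p$-version of Haagerup's criterion is false \cite[Section 7.6]{ArK}. All these criteria use the matricial order. One would like to know whether the two classes are visible in the Banach space $\L^p(M)$ alone and, more generally, what this space remembers of $M$ when $p \neq 2$.

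For isometries, the answer is Yeadon's theorem \cite{Yea}: an isometric embedding comes from a Jordan embedding of the algebras. Much less is known for isomorphisms. Haagerup, Rosenthal and Sukochev \cite{HRS} showed that the infinite-dimensional separable $\L^p$-spaces of approximately finite-dimensional semifinite algebras fall into thirteen isomorphism classes. Huang and Sukochev \cite{HuS} recently separated type $\mathrm{III}$ from the semifinite case. These results do not distinguish between $\mathrm{II}_1$ factors. Let $\Rc$ be the hyperfinite $\mathrm{II}_1$ factor. For $p=1$, it follows from \cite{HaP} that $\L^1(\VN(\F_2))$ is not isomorphic to $\L^1(\Rc)$, and from \cite{ChS,Pis2} that approximate finite-dimensionality is preserved by \textit{complete} isomorphisms. For some values of $p>1$, certain spaces can be separated by approximation properties \cite{JNRX,LaS}. However, if $1<p<\infty$, the spaces $\L^p(\VN(\F_2))$ and $\L^p(\Rc)$ both have the completely contractive approximation property \cite{JuR1} and each is finitely representable in the other. To our knowledge, it was not known whether they are isomorphic, or even completely isomorphic.

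In this paper, we solve the embedding problem for all $\mathrm{II}_1$ factors with separable preduals, up to $\ell^p$-sums. The answer involves the following relation. Apart from the opposite algebra, it is the stable embeddability studied by Popa and Vaes \cite{PoV}.

\begin{defi}
\label{def-prec}
Let $M$ and $N$ be $\mathrm{II}_1$ factors. We write $M \preceq N$ if $M$ or $M^\op$ is $*$-isomorphic to a subfactor of the amplification $N^t$ for some $0<t<\infty$.
\end{defi}

Our main result, Theorem \ref{thm-factors}, says that for any $1 \leq p<\infty$ with $p \neq 2$,
\begin{equation}
\label{eq-main}
\L^p(M) \text{ is isomorphic to a subspace of } \ell^p(\L^p(N))
\quad \Longleftrightarrow \quad M \preceq N.
\end{equation}
The embedding is not assumed to be positive, completely bounded or complemented. It follows that an isomorphism between $\L^p(M)$ and $\L^p(N)$ forces $M \preceq N$ and $N \preceq M$. The converse holds after taking $\ell^p$-sums, and without them for McDuff factors and free group factors (Theorem \ref{thm-classification}). Thus non-embedding theorems for factors become non-embedding theorems for Banach spaces. For example, the $\L^p$-spaces of $\Rc$, $\VN(\F_2)$, $\VN(\F_2 \times \F_2)$ and $\VN(\mathrm{SL}_3(\mathbb{Z}))$ are pairwise non-isomorphic (Corollary \ref{cor-examples}).

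The same method answers our first question for semifinite algebras. Approximate finite-dimensionality is preserved by Banach space isomorphisms of $\L^p$-spaces for $1<p<\infty$, $p \neq 2$ (Theorem \ref{thm-AFD}). Moreover, for $1 \leq p<\infty$, $p \neq 2$, an algebra $M$ has $\QWEP$ if and only if the finite-dimensional subspaces of $\L^p(M)$ embed into $S^p$ with uniformly bounded distortion (Theorem \ref{thm-QWEP}). For $p=1$ and distortion $1+\epsi$, this is a theorem of Kirchberg \cite{Kir}. Combined with \cite{JNVWY}, our result gives a $\mathrm{II}_1$ factor whose $\L^p$-spaces, $p \neq 2$, do not embed into any ultrapower of $S^p$.

Let us describe the proof. Given an embedding $u$, we look for a nonzero linear map $\varphi$ such that $|\varphi(g)|$ and $|\varphi(g)^*|$ do not depend on the unitary $g \in M$. Such a map is a weighted Jordan homomorphism. Having no invariant mean on the unitary group, we use a random walk. Averaging the kernels $u(a)^*u(b)$ and $u(a)u(b)^*$ along the walk gives a \textit{stationary} map $v$. If $x$ and $y$ are long random words, convexity forces $|v(xgy)|$ to forget $xg$, and $|v(xgy)^*|$ to forget $gy$. Two martingale limits then produce $\varphi$. Since we only take limits of kernels, the values of $\varphi$ stay in an amplification of $N \oplus N^\op$ and no ultrapower of $N$ appears. Finally, Khintchine inequalities of order two show that $\varphi$ is nonzero.

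Several ingredients have predecessors. Limits of square functions were used for embeddings of classical $\L^p$-spaces in \cite{JMST}. The martingale limits are in the spirit of Furstenberg \cite{Fur}, and the convexity argument is close to the purification of quantum trajectories of Maassen and K\"ummerer \cite{MaK}. Lemma \ref{lem-ergodic} is a variant of the double ergodicity theorems of Kaimanovich \cite{Kai} and of Das and Peterson \cite{DaP}.

The paper is organized as follows. Section \ref{sec-prelim} collects the inequalities and the convexity lemmas that we need. In Section \ref{sec-stationary}, we construct stationary maps and extract Jordan homomorphisms from them. In Section \ref{sec-embeddings}, we show that this construction applies to isomorphic embeddings, first for $p>2$ and then for $p<2$. Section \ref{sec-applications} contains the classification results and the characterization of $\QWEP$.

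\section{Preliminaries}
\label{sec-prelim}

\subsection{Noncommutative $\L^p$-spaces and von Neumann algebras}
\label{sec-Lp}

We refer to \cite{FaK} and \cite{PiX} for background. A von Neumann algebra is called tracial if it is equipped with a faithful normal tracial state $\tau$.

\paragraph{Convergence in measure.} Let $z$ be a measurable operator affiliated with a von Neumann algebra with a normal semifinite faithful trace $\tr$. We denote by $\mu_t(z)$ its singular numbers and we let
$$
\mm{z} \df \min\big\{1,\inf\{t>0 : \mu_t(z) \leq t\}\big\}.
$$
This subadditive functional satisfies $\mm{z^*z}=\mm{zz^*}$. It defines the measure topology, for which the measurable operators form a complete topological $*$-algebra. If $\mm{z}<\eta \leq 1$, there is a projection $f$ with $\tr(1-f) \leq \eta$ and $\norm{zf}_\infty \leq \eta$. For any projections $e$ and $f$, we have
\begin{equation}
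\label{eq-compression}
\mu_{t+\tr(1-e)+\tr(1-f)}(z) \leq \mu_t(fze).
\end{equation}
The closed balls of $\L^p$ are bounded and closed in measure.

For an arbitrary von Neumann algebra $N$, we use Haagerup's space $\L^p(N)$, which is isometric to the usual one if $N$ is semifinite. Its elements are measurable operators affiliated with a semifinite crossed product, and their polar parts belong to $N$. They satisfy $\mu_t(z)=t^{-1/p}\norm{z}_p$, so that convergence in measure is convergence in norm.

\paragraph{Centralizers and permanence properties.} Let $\omega$ be a normal state on $N$ with support $e$. We denote by $N_\omega$ the centralizer of $\omega$ in $eNe$. It is a tracial algebra and the range of a normal conditional expectation on $eNe$.

Recall that approximate finite-dimensionality is equivalent to injectivity. This property and $\QWEP$ hold for algebras of type $\mathrm{I}$. Both pass to opposite algebras, direct sums, tensor products with $\B(\ell^2)$, corners, ranges of normal conditional expectations and weak* closures of increasing unions, see \cite{Tak} and \cite{Oza1}. In particular, they pass from $N$ to any von Neumann subalgebra of $N_\omega$.

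\subsection{Khintchine and Grothendieck inequalities}

Let $(\epsi_i)$ and $(\epsi_j')$ be two independent Rademacher families on a diffuse probability space $\Omega$. Suppose $2 \leq p<\infty$. The noncommutative Khintchine inequalities \cite{PiX} say that for any finite family $(z_i)$ of $\L^p(N)$, with $c=(\sum z_i^*z_i)^{1/2}$ and $r=(\sum z_iz_i^*)^{1/2}$,
\begin{equation}
\label{eq-Khintchine}
\max\{\norm{c}_p,\norm{r}_p\}
\leq \Big\|\sum_i \epsi_i \ot z_i\Big\|_{\L^p(\Omega,\L^p(N))}
\leq C_p \max\{\norm{c}_p,\norm{r}_p\}.
\end{equation}
With a finite array $Z=(z_{xy})$ we associate the chaos $\widehat{Z} \df \sum \epsi_x\epsi_y' \ot z_{xy}$ and the four operators
$$
Z_c \df \Big(\sum z_{xy}^*z_{xy}\Big)^{\frac12}, \quad
Z_r \df \Big(\sum z_{xy}z_{xy}^*\Big)^{\frac12}, \quad
Z_m \df \sum e_{xy} \ot z_{xy}, \quad
Z_{m'} \df \sum e_{yx} \ot z_{xy}.
$$
Apply \eqref{eq-Khintchine} in the variable $x$. The resulting column and row are Rademacher sums in the variable $y$, and a second application gives
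\begin{equation}
\label{eq-chaos}
\norm{\widehat{Z}}_p \leq C_p^2 \max\big\{\norm{Z_c}_p,\norm{Z_r}_p,\norm{Z_m}_p,\norm{Z_{m'}}_p\big\}.
\end{equation}
We need a truncated version, obtained by an argument of \cite{DiR}. Let $\norm{z}_{4,t} \df (\int_t^\infty \mu_s(z)^4 \d s)^{1/4}$.

\begin{lemma}
\label{lem-truncated}
Let $N$ be a tracial von Neumann algebra and let $Z$ be a finite array in $\L^2(N)$. For any $t>0$, we have
$$
\norm{\widehat{Z}}_{4,4t} \leq C_4^2 \max\big\{\norm{Z_c}_{4,t},\norm{Z_r}_{4,t},\norm{Z_m}_{4,t},\norm{Z_{m'}}_{4,t}\big\}.
$$
\end{lemma}

\begin{proof}
Tensoring with $\L^\infty([0,1])$ does not change singular numbers, so we may suppose that $N$ is diffuse. Consider first a single family $(z_i)$, with $c$ and $r$ as above. There are projections $e$ and $f$, whose complements have trace at most $t$, such that $\norm{ce}_4 \leq \norm{c}_{4,t}$ and $\norm{fr}_4 \leq \norm{r}_{4,t}$. Applying \eqref{eq-Khintchine} to $(fz_ie)$ and using \eqref{eq-compression}, we obtain $\norm{\sum \epsi_i \ot z_i}_{4,2t} \leq C_4\max\{\norm{c}_{4,t},\norm{r}_{4,t}\}$. This argument is valid for any finite trace, and we iterate it as for \eqref{eq-chaos}.
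\end{proof}

The next statement is the dual form of the noncommutative little Grothendieck inequality. It is due to Pisier and Haagerup \cite{Haa2} for $p=1$ and to Lust-Piquard for $p>1$, see \cite{LPX}.

\begin{thm}
\label{thm-GT}
Let $N$ be a tracial von Neumann algebra. Suppose $1 \leq p<2$ and let $\rho \df \frac{p}{2-p}$. For any bounded map $u \co H \to \L^p(N)$ on a Hilbert space, there exists $D \in \L^\rho(N)_+$ with $\norm{D}_\rho \leq C_p'\norm{u}^2$ such that for each $a \in H$ we can write
\begin{equation}
\label{eq-GT}
u(a)=bD^{\frac12}+D^{\frac12}c \quad \text{with} \quad \norm{b}_2,\norm{c}_2 \leq \norm{a}_H.
\end{equation}
\end{thm}

\subsection{Convexity and convergence in measure}
\label{sec-convexity}

Here and in Section \ref{sec-stationary}, $\Nc$ is a properly infinite von Neumann algebra and we work in one of the following two settings. In each of them, we define a functional $\Phi$ on $\L^{s/2}(\Nc)_+$.
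\begin{itemize}
\item[(I)] We have $2<s<\infty$, we use Haagerup's spaces and $\Phi(X) \df \norm{X}_{s/2}^{s/2}$.
\item[(II)] We have $s=2$, the algebra $\Nc$ is semifinite, we use the spaces associated with a trace $\tr$ and $\Phi(X) \df -\tr(X(1+X)^{-1})$.
\end{itemize}
In both settings, $\Phi$ is bounded on bounded sets and $\Phi(z^*z)=\Phi(zz^*)$ for $z \in \L^s(\Nc)$.

\begin{lemma}
\label{lem-convexity}
For any $K,\epsi>0$, there exists $\eta>0$ with the following property. Let $X$ be a countably valued random element of $\L^{s/2}(\Nc)_+$ with $\norm{X}_{s/2} \leq K$, and let $Y$ be its conditional expectation with respect to a countable partition. Then $\E\Phi(X) \geq \E\Phi(Y)$, and if $\E\Phi(X)-\E\Phi(Y) \leq \eta$ then $\E\mm{X-Y} \leq \epsi$.
\end{lemma}

\begin{proof}
In setting (I), the Bochner $\L^{s/2}$-space with values in $\L^{s/2}(\Nc)$ is uniformly convex. In this space we have $\norm{Y} \leq \norm{\frac{X+Y}{2}} \leq \norm{X} \leq K$, and the result follows.

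In setting (II), let $R_X=(1+X)^{-1}$ and $R_Y=(1+Y)^{-1}$. We have
$$
R_X-R_Y=-R_Y(X-Y)R_Y+R_Y(X-Y)R_X(X-Y)R_Y.
$$
The first term on the right has expectation zero. Hence $\E\Phi(X)-\E\Phi(Y)=\E\norm{H}_2^2$, where $H=R_X^{1/2}(X-Y)R_Y$. Since $X-Y=(1+X)^{1/2}H(1+Y)$, we have for any $t>0$
$$
\mu_{3t}(X-Y) \leq (1+K/t)^{\frac32}\,t^{-\frac12}\norm{H}_2.
$$
We conclude with Markov's inequality.
\end{proof}

\begin{lemma}
\label{lem-convergence}
\begin{enumerate}
\item Let $(X_m)$ be a uniformly bounded martingale in $\L^{s/2}(\Nc)_+$, with respect to countable partitions. Then $(X_m)$ converges in probability for the distance $\mm{\cdot}$.
\item Let $(\alpha_k)$ be a sequence of finitely supported probability measures on a set $G$ and let $F_i \co G \to \L^{s/2}(\Nc)_+$, $i \geq 1$, be bounded functions. There exist $\alpha_k' \in \mathrm{conv}\{\alpha_j : j \geq k\}$ such that $(\int F_i \d\alpha_k')_k$ converges in measure for each $i$.
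\end{enumerate}
\end{lemma}

\begin{proof}
1. The sequence $(\E\Phi(X_m))$ is nondecreasing and bounded. By Lemma \ref{lem-convexity}, $(X_m)$ is Cauchy in probability.

2. We can suppose that $\norm{F_i(x)}_{s/2} \leq 1$. Let $\Psi(\alpha)=\sum_i 2^{-i}\Phi(\int F_i \d\alpha)$ and let $m_k$ be the infimum of $\Psi$ on $\mathrm{conv}\{\alpha_j : j \geq k\}$. The sequence $(m_k)$ is nondecreasing and bounded. Choose $\alpha_k'$ in this convex set with $\Psi(\alpha_k') \leq m_k+\frac1k$. Then
$$
\tfrac12\Psi(\alpha_k')+\tfrac12\Psi(\alpha_l')-\Psi\big(\tfrac12\alpha_k'+\tfrac12\alpha_l'\big) \xrightarrow[k,l \to \infty]{} 0.
$$
Each index $i$ contributes a nonnegative amount to the left hand side. By Lemma \ref{lem-convexity} for two-valued random elements, $(\int F_i \d\alpha_k')_k$ is Cauchy in measure.
\end{proof}

\section{Stationary maps and Jordan homomorphisms}
\label{sec-stationary}

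In this section, we first associate a stationary map with an arbitrary bounded map. We then prove, in Theorem \ref{thm-Jordan}, that a nondegenerate stationary map gives a Jordan homomorphism. Throughout, $M$ is a tracial von Neumann algebra of type $\mathrm{II}_1$ with separable predual and center-valued trace $\mathrm{T}$.

\subsection{Random walks on the unitary group}

For each $n \geq 1$, fix projections $q_{n,1},\ldots,q_{n,n}$ of $M$ with sum $1$ and $\mathrm{T}(q_{n,j})=\frac1n$, and let $t_n \df \sum_j \mathrm{e}^{2\pi \mathrm{i}j/n}q_{n,j}$. Let $G$ be a countable subgroup of the unitary group of $M$ which is $\norm{\cdot}_2$-dense and contains all the $t_n$. We denote by $A$ its linear span in $M$. Note that $A$ contains the $q_{n,j}$.

We fix a probability measure $\nu$ on $G$ with full support. A \textit{word} of length $m$ is a product of $m$ independent random elements of law $\nu$. A sequence $(\alpha_k)$ of finitely supported probability measures on $G$ is \textit{asymptotically invariant} if
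$$
\norm{\alpha_k*\nu-\alpha_k}_{\ell^1}+\norm{\nu*\alpha_k-\alpha_k}_{\ell^1} \to 0.
$$
Such sequences exist: truncate the Ces\`aro means of the convolution powers of $\nu$. This property is preserved by the convex combinations of Lemma \ref{lem-convergence}.

Consider the contraction $P(b) \df \sum_g \nu(g)gbg^*$ on $\L^2(M)$. By strict convexity, its fixed vectors commute with $G$, hence are central. So the Ces\`aro means of its powers converge strongly to $\mathrm{T}$.

\begin{lemma}
\label{lem-Dixmier}
If $(\alpha_k)$ is asymptotically invariant and $b \in M$, then $\int xbx^* \d\alpha_k(x)$ and $\int x^*bx \d\alpha_k(x)$ converge to $\mathrm{T}(b)$ in $\L^r(M)$ for any $r<\infty$.
\end{lemma}

\begin{proof}
We have $\int x(c-Pc)x^* \d\alpha_k(x) \to 0$ for any $c \in \L^2(M)$, and $b-\mathrm{T}(b)$ lies in the closure of the range of $1-P$. This gives the first convergence in $\L^2$, hence in $\L^r$ since the sequence is bounded in $M$. The second one is symmetric.
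\end{proof}

Sesquilinear maps are antilinear in the first variable. A sesquilinear map $Q$ from $A \times A$ into a Banach space is \textit{left stationary} if $\sum_g \nu(g)Q(ga,gb)=Q(a,b)$, and \textit{right stationary} if $\sum_g \nu(g)Q(ag,bg)=Q(a,b)$, for all $a,b \in A$.

\begin{lemma}
\label{lem-ergodic}
Suppose that $Q$ is left and right stationary and that $\norm{Q(a,b)} \leq C\norm{a}_2\norm{b}_2$. Then for any $1 \leq j \leq n$ and any $y \in G$, we have $Q(q_{n,j}y,q_{n,j}y)=\frac1n Q(1,1)$.
\end{lemma}

\begin{proof}
Let $g_1,g_2,\ldots$ be independent of law $\nu$ and let $w_k=g_1 \cdots g_k$. Fix $g,c \in G$ and put $c_k=1_{\{g_k=g\}}w_{k-1}cw_{k-1}^*$. For $k \leq m$, using stationarity $k-1$ times on the left and $m-k$ times on the right, we have $\nu(g)Q(g,cg)=\E Q(w_m,c_kw_m)$. Therefore
\begin{equation}
\label{eq-average}
\nu(g)Q(g,cg)=\E Q(w_m,Y_mw_m) \quad \text{where} \quad Y_m=\frac1m\sum_{k=1}^m c_k.
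\end{equation}
If $c=1$, the law of large numbers gives $\E|Y_m-\nu(g)| \to 0$. Since $\E Q(w_m,w_m)=Q(1,1)$, we obtain $Q(g,g)=Q(1,1)$.

Now suppose that $\mathrm{T}(c)=0$. For $k<l$, we have $\E\tau(c_k^*c_l)=\nu(g)^2\tau(c^*gP^{l-k-1}(c)g^*)$. The Ces\`aro means of $(P^i(c))_i$ tend to zero, so $\E\norm{Y_m}_2^2 \to 0$. By \eqref{eq-average}, we deduce that $Q(g,cg)=0$.

Finally, $q_{n,j}y=\frac1n\sum_{k=0}^{n-1}\mathrm{e}^{-2\pi\mathrm{i}jk/n}t_n^ky$ and $\mathrm{T}(t_n^k)=0$ for $0<|k|<n$. So only the $n$ diagonal terms remain in the expansion of $Q(q_{n,j}y,q_{n,j}y)$.
\end{proof}

\subsection{Construction of stationary maps}

Recall that $s$ and $\Nc$ are as in Section \ref{sec-convexity}. We fix an infinite sequence $(S_i)$ of isometries of $\Nc$ with orthogonal ranges, which we may also index by $G$.

\begin{defi}
A linear map $v \co A \to \L^s(\Nc)$ is $K$-bounded if $\norm{v(a)}_s \leq K\norm{a}_s$ for any $a \in A$. Such a map is left stationary, respectively right stationary, if for any $a,b \in A$
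$$
\sum_g \nu(g)v(ga)^*v(gb)=v(a)^*v(b), \quad \text{respectively} \quad \sum_g \nu(g)v(ag)v(bg)^*=v(a)v(b)^*.
$$
It is stationary if it has both properties.
\end{defi}

The following lemma lets us pass to the limit in one of the two kernels without losing the identities satisfied by the other.

\begin{lemma}
\label{lem-limit}
Let $(v_k)$ be a sequence of $K$-bounded maps such that $v_k(a)v_k(b)^*$ converges in measure for all $a,b \in G$.
\begin{enumerate}
\item There exists a $K$-bounded map $v$ with $v(a)v(b)^*=\lim_k v_k(a)v_k(b)^*$ for all $a,b \in A$. We call it a right limit of $(v_k)$.
\item Let $(\lambda_j)$ be a summable sequence of scalars and let $(a_j)$, $(b_j)$ be sequences of $A$ which are bounded in $M$. If $\sum_j \lambda_jv_k(a_j)^*v_k(b_j) \to 0$ in measure, then $\sum_j \lambda_jv(a_j)^*v(b_j)=0$. In particular, if each $v_k$ is left stationary then so is $v$.
\end{enumerate}
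The symmetric statements hold for left limits, defined by $v(a)^*v(b)=\lim_k v_k(a)^*v_k(b)$.
\end{lemma}

\begin{proof}
1. Choose an algebraic basis $(d_i)$ of $A$ with $\sum \norm{d_i}_s<\infty$. The matrix $X=[\lim_k v_k(d_i)v_k(d_j)^*]$ has absolutely summable entries and positive finite corners. So it is a positive element of $\L^{s/2}(\B(\ell^2) \otvn \Nc)$. We let $v(d_i)=\sum_j (X^{1/2})_{ij}S_j^*$. Then $v(d_i)v(d_j)^*=X_{ij}$. The bound follows since balls are closed in measure.

2. Denote the two sums by $W_k$ and $W$. For $c,c' \in A$, we have
$$
v_k(c)W_kv_k(c')^*=\sum_j \lambda_j\big(v_k(c)v_k(a_j)^*\big)\big(v_k(b_j)v_k(c')^*\big).
$$
The left hand side tends to zero in measure. On the right, each term converges and the tails of the series are uniformly small in measure. Hence $v(c)Wv(c')^*=0$. If $e$ is the supremum of the right supports of the $v(c)$, we infer that $eWe=0$. But $W=eWe$.
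\end{proof}

For a linear map $u$ on $A$, an element $a \in A$ and finitely supported probability measures $\alpha,\beta$ on $G$, we introduce the array
$$
Z(u,a,\alpha,\beta) \df \big(\sqrt{\alpha(x)\beta(y)}\,u(xay)\big)_{x,y \in G}.
$$

\begin{prop}
\label{prop-stationary}
Let $u \co A \to \L^s(\Nc)$ be $K$-bounded. There exist asymptotically invariant sequences $(\alpha_k)$ and $(\beta_l)$, a $K$-bounded stationary map $v$, and a left and right stationary sesquilinear map $Q \co A \times A \to \L^{s/2}(\Nc)$ with $\norm{Q(a,b)}_{s/2} \leq K^2\norm{a}_s\norm{b}_s$, such that for any $a \in A$ the arrays $Z=Z(u,a,\alpha_k,\beta_l)$ satisfy
\begin{equation}
\label{eq-iterated}
\lim_l\lim_k \mm{|Z_m|^2}=\mm{|v(a)|^2} \quad \text{and} \quad \lim_l\lim_k \mm{Z_c^2-Q(a,a)}=0.
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma \ref{lem-convergence} to the functions $x \mapsto |u(xa)|^2$, where $a$ runs over the elements $g+\mathrm{i}^jh$ with $g,h \in G$. By polarization, we obtain an asymptotically invariant sequence $(\alpha_k)$ such that $\int u(xa)^*u(xb) \d\alpha_k(x)$ converges in measure for all $a,b \in A$. Let $u'$ be a left limit of the $K$-bounded maps $a \mapsto \sum_x \sqrt{\alpha_k(x)}S_xu(xa)$, so that
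$$
u'(a)^*u'(b)=\lim_k \int u(xa)^*u(xb) \d\alpha_k(x).
$$
Since $\norm{\alpha_k*\nu-\alpha_k}_{\ell^1} \to 0$, the map $u'$ is left stationary.

We now apply the same lemma simultaneously to the functions $y \mapsto |u'(ay)^*|^2$ and $y \mapsto |u'(ay)|^2$. We obtain an asymptotically invariant sequence $(\beta_l)$ such that the $K$-bounded maps $v_l(a)=\sum_y \sqrt{\beta_l(y)}u'(ay)S_y^*$ have a right limit $v$, and such that the limits
$$
Q(a,b) \df \lim_l \int u'(ay)^*u'(by) \d\beta_l(y)
$$
exist. Since $\norm{\nu*\beta_l-\beta_l}_{\ell^1} \to 0$, both $v$ and $Q$ are right stationary. The left stationarity of $u'$ passes to $Q$ and to each $v_l$, hence to $v$ by Lemma \ref{lem-limit}.

Fix $l$. As $k \to \infty$, the finite matrix $Z_m^*Z_m$ converges in measure to $R^*R$, where $R$ is the row $(\sqrt{\beta_l(y)}u'(ay))_y$. Since $RR^*=v_l(a)v_l(a)^*$, we obtain the first part of \eqref{eq-iterated}. The second part is the definition of $Q$.
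\end{proof}

\subsection{From stationary maps to Jordan homomorphisms}

We say that a stationary map $v$ is \textit{degenerate} if $\E\mm{|v(w_m)|^2} \to 0$, where $w_m$ is a word of length $m$.

\begin{thm}
\label{thm-Jordan}
Let $v \co A \to \L^s(\Nc)$ be a $K$-bounded stationary map which is not degenerate. Then there exist a normal state $\omega$ on $\Nc$ and a unital normal Jordan $*$-homomorphism $\theta \co M \to \Nc_\omega$. In setting {\rm(I)}, every nonzero $K$-bounded stationary map is nondegenerate.
\end{thm}

\begin{proof}
\textit{Step 1: the moduli stabilize.} If $w$ and $w'$ are independent words, stationarity gives
\begin{equation}
\label{eq-martingale}
\E\big(|v(w'w)|^2 \,\big|\, w\big)=|v(w)|^2 \quad \text{and} \quad \E\big(|v(ww')^*|^2 \,\big|\, w\big)=|v(w)^*|^2.
\end{equation}
By Lemma \ref{lem-convexity}, the bounded sequence $\gamma_n \df \E\Phi(|v(w_n)|^2)=\E\Phi(|v(w_n)^*|^2)$ is nondecreasing. In setting (I), if $v \neq 0$ we get $\E\norm{v(w_n)}_s^s \geq \gamma_1>0$, which proves the last assertion.

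Since $\sup_m(\gamma_{n+m}-\gamma_n) \to 0$, Lemma \ref{lem-convexity} provides $\delta_n \to 0$ with the following property. If $w$ has length $n$ and $w'$ has arbitrary length, then
$$
\E\mm{|v(w'w)|^2-|v(w)|^2} \leq \delta_n \quad \text{and} \quad \E\mm{|v(ww')^*|^2-|v(w)^*|^2} \leq \delta_n.
$$
Let $g_1,h_1,g_2,h_2,\ldots$ be independent of law $\nu$ and put $x_n=g_n \cdots g_1$ and $y_m=h_1 \cdots h_m$. Let $g \in G$. Conditioning on the event that the first letter of $w'$ is $g$, we obtain
\begin{align}
\E\mm{|v(gy_m)|^2-|v(y_m)|^2} &\leq \delta_m/\nu(g), \label{eq-right}\\
\E\mm{|v(x_ngy_m)^*|^2-|v(x_ny_m)^*|^2} &\leq 2\delta_n/\nu(g). \label{eq-left}
\end{align}
For \eqref{eq-left}, we compared both terms with $|v(x_n)^*|^2$.

\smallskip
\noindent\textit{Step 2: the limit on the right.} For any $a \in A$, the sequence $(|v(ay_m)^*|^2)_m$ is a uniformly bounded martingale. By Lemma \ref{lem-convergence} and polarization, $v(ay_m)v(by_m)^*$ converges in probability to some $\Lambda(a,b)$, which only depends on $(h_j)$. Since $G$ is countable and by \eqref{eq-right}, there is a subsequence of $(y_m)$ along which, almost surely, these convergences hold for all $a,b \in A$ and $|v(gy_m)|^2-|v(y_m)|^2 \to 0$ for all $g \in G$.

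Let $m \to \infty$ in \eqref{eq-left} and choose an increasing sequence $(n_i)$ with $\sum_i \delta_{n_i}<\infty$. Then almost surely
\begin{equation}
\label{eq-Lambda}
\Lambda(x_{n_i}g,x_{n_i}g)-\Lambda(x_{n_i},x_{n_i}) \xrightarrow[i \to \infty]{} 0, \qquad g \in G.
\end{equation}
Since $v$ is nondegenerate, $\Lambda(1,1) \neq 0$ with positive probability. By Fubini's theorem, we can fix a realization of $(h_j)$ for which the convergences of the previous paragraph hold, $\Lambda(1,1) \neq 0$, and \eqref{eq-Lambda} holds for almost every $(g_j)$.

Let $v'$ be a right limit of the left stationary maps $a \mapsto v(ay_m)$ along our subsequence. We have $v'(a)v'(b)^*=\Lambda(a,b)$. By Lemma \ref{lem-limit}, the map $v'$ is left stationary and
\begin{equation}
\label{eq-vprime}
|v'(g)|^2=|v'(1)|^2 \neq 0, \qquad g \in G.
\end{equation}

\smallskip
\noindent\textit{Step 3: the limit on the left.} For any $a \in A$, the sequence $(|v'(x_na)|^2)_n$ is a uniformly bounded martingale. Passing to a subsequence of $(n_i)$, we can fix a realization of $(g_j)$ for which \eqref{eq-Lambda} holds and the maps $a \mapsto v'(x_{n_i}a)$ have a left limit $\varphi$. Using \eqref{eq-vprime} for the first identity, and \eqref{eq-Lambda} with Lemma \ref{lem-limit} for the second, we obtain for any $g \in G$
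\begin{equation}
\label{eq-moduli}
\varphi(g)^*\varphi(g)=\varphi(1)^*\varphi(1) \neq 0 \quad \text{and} \quad \varphi(g)\varphi(g)^*=\varphi(1)\varphi(1)^*.
\end{equation}
The map $\varphi$ extends to a bounded map on $\L^s(M)$. By density, \eqref{eq-moduli} holds for every unitary $g$ of $M$.

\smallskip
\noindent\textit{Step 4: the homomorphism.} After rescaling, write $\varphi(1)=Uh$ for the polar decomposition, with $\norm{h}_s=1$. Let $\omega$ be the normal state with density $h^s$ and let $e$ be its support. By \eqref{eq-moduli}, for any unitary $g$, the operator $U^*\varphi(g)$ and its adjoint both have modulus $h$. So $U^*\varphi(g)=\theta(g)h$ for a unitary $\theta(g)$ of $e\Nc e$ which commutes with $h$, hence belongs to $\Nc_\omega$.

The unitaries span $M$ and $z \mapsto zh$ is injective on $e\Nc e$. Therefore the formula $U^*\varphi(a)=\theta(a)h$ defines a unital linear map $\theta \co M \to \Nc_\omega$. It preserves unitaries, so it is bounded. For a selfadjoint $a$, expand the identity $\theta(\mathrm{e}^{\mathrm{i}ta})^*\theta(\mathrm{e}^{\mathrm{i}ta})=e$ in powers of $t$. The first order gives $\theta(a)^*=\theta(a)$ and the second order gives $\theta(a^2)=\theta(a)^2$. Finally, $|\omega(\theta(a))| \leq \norm{\varphi(a)}_s$ shows that $\omega \circ \theta$ is normal. Since $\omega$ is faithful on $\Nc_\omega$, the map $\theta$ is normal.
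\end{proof}

\section{Isomorphic embeddings}
\label{sec-embeddings}

In this section, we prove that the stationary map associated with an isomorphic embedding is nondegenerate. This gives the following result. For any von Neumann algebra $N$, we let $N^\sharp \df \B(\ell^2) \otvn (N \oplus N^\op)$.

\begin{thm}
\label{thm-rigidity}
Let $M$ be a tracial von Neumann algebra of type $\mathrm{II}_1$ with separable predual and let $N$ be a von Neumann algebra. Suppose $1 \leq p<\infty$ and $p \neq 2$. If $p<2$, we suppose that $N$ is tracial. If $\L^p(M)$ is isomorphic to a subspace of $\L^p(N)$, then
\begin{equation}
\label{eq-conclusion}
\text{there is a nonzero normal $*$-homomorphism } M \to (N^\sharp)_\omega \text{ for some normal state } \omega.
\end{equation}
\end{thm}

We identify the Banach spaces $\L^s(N)$ and $\L^s(N^\op)$. With a bounded map $u \co \L^s(M) \to \L^s(N)$, we associate the map $u^\sharp \co A \to \L^s(N^\sharp)$, $a \mapsto e_{11} \ot (u(a) \oplus u(a))$. If $Z$ and $Z^\sharp$ are corresponding arrays for $u$ and $u^\sharp$, then
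\begin{equation}
\label{eq-sharp}
Z^\sharp_c=e_{11} \ot (Z_c \oplus Z_r), \quad \text{and } Z^\sharp_m \text{ has the same singular numbers as } Z_m \oplus Z_{m'}.
\end{equation}
Below, $v$, $Q$, $(\alpha_k)$ and $(\beta_l)$ are given by Proposition \ref{prop-stationary} applied to $u^\sharp$ with $\Nc=N^\sharp$.

To obtain \eqref{eq-conclusion}, it suffices to show that $v$ is nondegenerate. Indeed, by \cite{Sto}, the map $\theta$ of Theorem \ref{thm-Jordan} is the sum of a normal $*$-homomorphism and a normal $*$-antihomomorphism. If the first one is zero, we compose $\theta$ with a $*$-antiautomorphism of $N^\sharp$.

Finally, observe that for $Z=Z(u,a,\alpha,\beta)$ we have
\begin{equation}
\label{eq-hatZ}
\widehat{Z}=u(\mathbf{x}a\mathbf{y}) \quad \text{where} \quad \mathbf{x} \df \sum_x \epsi_x\sqrt{\alpha(x)}\,x \quad \text{and} \quad \mathbf{y} \df \sum_y \epsi_y'\sqrt{\beta(y)}\,y.
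\end{equation}

\subsection{The case $p>2$}

\begin{proof}[Proof of Theorem \ref{thm-rigidity} for $p>2$]
We use setting (I) with $s=p$. Suppose that $\norm{a}_p \leq \norm{u(a)}_p \leq K\norm{a}_p$ for any $a \in \L^p(M)$. Choose $n$ with $n^{\frac12-\frac1p}>2KC_p^3$. Let $q=q_{n,1}$ and $Z=Z(u,q,\alpha_k,\beta_l)$. Using \eqref{eq-hatZ} and the first inequality of \eqref{eq-Khintchine}, with a column in $x$ and then a row in $y$, we have
$$
\norm{\widehat{Z}}_p \geq \norm{\mathbf{x}q\mathbf{y}}_p \geq \norm{q\mathbf{y}}_p \geq \norm{q}_p=n^{-\frac1p}.
$$
Next, consider a single Rademacher family $(\epsi_{xy})$ indexed by the pairs. By \eqref{eq-Khintchine} in $\L^p(N)$ and then in $\L^p(M)$,
\begin{align*}
\max\{\norm{Z_c}_p,\norm{Z_r}_p\}
&\leq K\Big\|\sum_{x,y} \epsi_{xy} \ot \sqrt{\alpha_k(x)\beta_l(y)}\,xqy\Big\|_p \\
&\leq KC_p\max\bigg\{\Big\|\int y^*qy \d\beta_l(y)\Big\|_{\frac p2}^{\frac12},\Big\|\int xqx^* \d\alpha_k(x)\Big\|_{\frac p2}^{\frac12}\bigg\}.
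\end{align*}
By Lemma \ref{lem-Dixmier}, for all large $k$ and $l$ this is at most $2KC_pn^{-1/2}<C_p^{-2}n^{-1/p}$. Then \eqref{eq-chaos} and \eqref{eq-sharp} give
$$
\norm{Z_m^\sharp}_p \geq \max\{\norm{Z_m}_p,\norm{Z_{m'}}_p\} \geq C_p^{-2}n^{-\frac1p}.
$$
By \eqref{eq-iterated}, we infer that $v(q) \neq 0$. So $v$ is nondegenerate by Theorem \ref{thm-Jordan}.
\end{proof}

\subsection{The case $p<2$}

We deduce this case from a statement on $\L^2$, which will be used again in Section \ref{sec-QWEP}.

\begin{prop}
\label{prop-L2}
Let $M$ be as in Theorem \ref{thm-rigidity} and let $N$ be a tracial von Neumann algebra. Let $u \co \L^2(M) \to \L^2(N)$ be a bounded map with the following properties.
\begin{enumerate}
\item For any $\epsi>0$, there is a constant $K_\epsi$ with $\norm{u(a)}_1 \leq \epsi\norm{a}_2+K_\epsi\norm{a}_1$ for any $a \in M$.
\item There exists $\delta>0$ such that $\norm{u(g)}_1 \geq 2\delta$ for any unitary $g$ of $M$.
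\end{enumerate}
Then \eqref{eq-conclusion} holds.
\end{prop}

\begin{proof}
We use setting (II). Suppose that $v$ is degenerate. Let $K=\norm{u}$ and choose $0<\gamma<1$ with $2K\sqrt{\gamma} \leq \delta$. By H\"older's inequality, for any unitary $g$ and any projection $f$ of $N$,
\begin{equation}
\label{eq-lower}
\tau(1-f) \leq \gamma \quad \Longrightarrow \quad \norm{fu(g)f}_1 \geq \delta.
\end{equation}
Write $Q(1,1)=e_{11} \ot (Q_c \oplus Q_r)$ with $Q_c,Q_r \in \L^1(N)_+$. Choose $\lambda>0$ such that the projection $f_0=1_{[0,\lambda]}(Q_c+Q_r)$ satisfies $\tau(1-f_0) \leq \frac{\gamma}{2}$, and put $L=C_4^2\max\{\lambda+1,K\}^{1/2}$. Let $\epsi>0$, $n \geq 1$ and $0<\eta \leq \frac{\gamma}{4n}$. Note that $L$ does not depend on these three parameters.

\smallskip
\noindent\textit{Step 1: choice of the arrays.} For $g \in G$, the law of $gw_m$ is dominated by $\nu(g)^{-1}$ times the law of $w_{m+1}$. By degeneracy and linearity, $v(aw_m)$ tends to zero in probability for any $a \in A$. So there exists $y_0 \in G$ such that the elements $b_j \df \sqrt{n}\,q_{n,j}y_0$ satisfy $\mm{|v(b_j)|^2}<\eta$ for $1 \leq j \leq n$. We have $\norm{b_j}_2=1$, and $Q(b_j,b_j)=Q(1,1)$ by Lemma \ref{lem-ergodic}. By \eqref{eq-iterated} and \eqref{eq-sharp}, we can find $\alpha=\alpha_k$ and $\beta=\beta_l$ such that each of the $n$ arrays $Z=Z(u,b_j,\alpha,\beta)$ satisfies
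$$
\mu_\eta(Z_m)^2 \leq \eta, \quad \mu_\eta(Z_{m'})^2 \leq \eta, \quad \mm{Z_c^2-Q_c}<\eta, \quad \mm{Z_r^2-Q_r}<\eta.
$$
Taking the infimum of $f_0$ and of $2n$ further projections, we obtain a projection $f$ of $N$ with $\tau(1-f) \leq \gamma$ such that $fZ_c^2f \leq \lambda+1$ and $fZ_r^2f \leq \lambda+1$ for all these arrays. Moreover, $\norm{Z_m}_{4,\eta}^4 \leq \mu_\eta(Z_m)^2\norm{Z_m}_2^2 \leq K^2$, and similarly for $Z_{m'}$.

Put $F(a) \df fu(\mathbf{x}a\mathbf{y})f \in \L^2(\L^\infty(\Omega) \otvn N)$. Lemma \ref{lem-truncated}, applied to the arrays compressed by $f$, gives $\norm{F(b_j)}_{4,4\eta} \leq L$.

\smallskip
\noindent\textit{Step 2: an upper estimate.} We have $\E\norm{\mathbf{x}b_j\mathbf{y}}_2^2=1$ and
$$
\E\norm{\mathbf{x}b_j\mathbf{y}}_1 \leq \sqrt{n}\,\E\big(\norm{\mathbf{x}q_{n,j}}_2\norm{q_{n,j}y_0\mathbf{y}}_2\big) \leq n^{-\frac12}.
$$
Hence $\norm{F(b_j)}_2 \leq K$ and $\norm{F(b_j)}_1 \leq \kappa \df \epsi+K_\epsi n^{-1/2}$. Cutting $F(b_j)$ by a projection of trace $4\eta$ which carries its largest singular numbers, we write $F(b_j)=F_j'+F_j''$ with
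$$
\norm{F_j'}_2 \leq \norm{F_j'}_1^{\frac13}\norm{F_j'}_4^{\frac23} \leq \kappa^{\frac13}L^{\frac23} \quad \text{and} \quad \norm{F_j''}_{\frac43} \leq K(4\eta)^{\frac14}.
$$
Choose signs $\sigma_j$ with $\norm{\sum \sigma_jF_j'}_2^2 \leq \sum \norm{F_j'}_2^2$. The element $g=n^{-1/2}\sum \sigma_jb_j$ is a unitary of $M$ and
\begin{equation}
\label{eq-upper}
\norm{F(g)}_{\frac43} \leq \kappa^{\frac13}L^{\frac23}+\sqrt{n}\,K(4\eta)^{\frac14}.
\end{equation}

\smallskip
\noindent\textit{Step 3: a lower estimate.} By \eqref{eq-lower}, there are contractions $z_{xy}$ of $N$ with $\tau(z_{xy}fu(xgy)f) \geq \delta$. By \eqref{eq-Khintchine} used twice, the element $W=\sum \epsi_x\epsi_y' \ot \sqrt{\alpha(x)\beta(y)}z_{xy}$ satisfies $\norm{W}_4 \leq C_4^2$. Thus
$$
\delta \leq \E\tau(WF(g)) \leq C_4^2\norm{F(g)}_{\frac43}.
$$
This contradicts \eqref{eq-upper} if we take $\epsi$ small, then $n$ large, and finally $\eta$ small.
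\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigidity} for $p<2$]
Let $u_0 \co \L^p(M) \to \L^p(N)$ be bounded with $\norm{u_0(a)}_p \geq \norm{a}_p$. We apply Theorem \ref{thm-GT} to its restriction to $\L^2(M)$. Let $f=1_{[0,\lambda]}(D)$ and $u(a)=fu_0(a)f$. By \eqref{eq-GT}, we have $\norm{u(a)}_2 \leq 2\sqrt{\lambda}\norm{a}_2$. Since $\frac1p=\frac12+\frac{1}{2\rho}$, H\"older's inequality and \eqref{eq-GT} also give, for some absolute constant $C$,
$$
\norm{u_0(a)-u(a)}_p \leq 2\bigg(\int_0^{\tau(1-f)}\mu_t(u_0(a))^p \d t\bigg)^{\frac1p} \leq C\norm{a}_2\bigg(\int_0^{\tau(1-f)}\mu_t(D)^\rho \d t\bigg)^{\frac{1}{2\rho}}.
$$
So for $\lambda$ large enough, $\norm{u(g)}_p \geq \frac12$ for any unitary $g$. We now use the inequality $\norm{z}_p \leq \norm{z}_1^{1/\rho}\norm{z}_2^{1-1/\rho}$. With $z=u(g)$, it gives the second assumption of Proposition \ref{prop-L2}. With $z=a$, it gives the first one, since $\norm{u(a)}_1 \leq \norm{u_0}\norm{a}_p$.
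\end{proof}

\section{Applications}
\label{sec-applications}

In this section, we first classify the $\L^p$-spaces of $\mathrm{II}_1$ factors. We then turn to approximately finite-dimensional algebras and to $\QWEP$.

\subsection{The $\L^p$-spaces of $\mathrm{II}_1$ factors}

\begin{thm}
\label{thm-factors}
Let $M$ and $N$ be $\mathrm{II}_1$ factors with separable preduals. Suppose $1 \leq p<\infty$ and $p \neq 2$. The following are equivalent.
\begin{enumerate}
\item $\L^p(M)$ is isomorphic to a subspace of $\ell^p(\L^p(N))$.
\item $\L^p(M)$ is isomorphic to a complemented subspace of a finite power of $\L^p(N)$.
\item $M \preceq N$.
\end{enumerate}
\end{thm}

\begin{proof}
3. $\Rightarrow$ 2.: The spaces $\L^p(M)$ and $\L^p(M^\op)$ are isometric. Using a conditional expectation and a compression, one of them is complemented in $\L^p(\M_n(N))$ for some $n$. The latter space is isomorphic to $\L^p(N)^{n^2}$. The implication 2. $\Rightarrow$ 1. is obvious.

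1. $\Rightarrow$ 3.: The algebra $\ell^\infty \otvn N$ admits a faithful normal tracial state and its $\L^p$-space is isometric to $\ell^p(\L^p(N))$. Let $\Nc=(\ell^\infty \otvn N)^\sharp$, which is a direct sum of copies of $\B(\ell^2) \otvn N$ and $\B(\ell^2) \otvn N^\op$. Theorem \ref{thm-rigidity} gives a nonzero normal $*$-homomorphism $\pi \co M \to \Nc_\omega$. Its range commutes with the density $h$ of $\omega$ with respect to the trace of $\Nc$. Choose a minimal central projection $z$ of $\Nc$ and $\epsi>0$ such that $f=\pi(1)z1_{(\epsi,\infty)}(h)$ is nonzero. This projection has finite trace, so $f\Nc f$ is an amplification of $N$ or of $N^\op$. The map $a \mapsto \pi(a)f$ is a unital normal embedding of $M$ into $f\Nc f$.
\end{proof}

\begin{thm}
\label{thm-classification}
Let $M$ and $N$ be $\mathrm{II}_1$ factors with separable preduals. Suppose $1 \leq p<\infty$ and $p \neq 2$. Consider the following properties.
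\begin{enumerate}
\item $\L^p(M)$ and $\L^p(N)$ are isomorphic.
\item $\ell^p(\L^p(M))$ and $\ell^p(\L^p(N))$ are isomorphic.
\item $M \preceq N$ and $N \preceq M$.
\end{enumerate}
Then {\rm 1.} $\Rightarrow$ {\rm 2.} $\Leftrightarrow$ {\rm 3.} If $\M_2(M)$ is isomorphic to a subfactor of $M$ and $\M_2(N)$ to a subfactor of $N$, the three properties are equivalent.
\end{thm}

\begin{proof}
The implication 1. $\Rightarrow$ 2. is obvious and 2. $\Rightarrow$ 3. follows from Theorem \ref{thm-factors}. Under 3., the same theorem shows that each of the two spaces of 2. is isomorphic to a complemented subspace of the other. Each is isomorphic to its square, so Pe{\l}czy\'nski's decomposition method gives 2.

Suppose that $\iota \co \M_2(M) \to M$ is a unital normal embedding, and let $\iota_j(a)=\iota(e_{jj} \ot a)$. The maps $\iota_2^k\iota_1$, $k \geq 0$, have orthogonal supports and define a normal embedding of $\ell^\infty \otvn M$ into $M$. Hence $\ell^p(\L^p(M))$ is complemented in $\L^p(M)$, and the decomposition method shows that these two spaces are isomorphic. This proves the last assertion.
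\end{proof}

The last assumption holds for McDuff factors and, by \cite{Dyk}, for free group factors.

\begin{cor}
\label{cor-examples}
Suppose $1 \leq p<\infty$ and $p \neq 2$.
\begin{enumerate}
\item In the list $\L^p(\Rc)$, $\L^p(\VN(\F_2))$, $\L^p(\VN(\F_2 \times \F_2))$, $\L^p(\VN(\mathrm{SL}_3(\mathbb{Z})))$, no space is isomorphic to a subspace of a preceding one.
\item Among the $\L^p$-spaces of $\mathrm{II}_1$ factors with separable preduals, there are uncountably many isomorphism classes, and no space contains isomorphic copies of all the others.
\end{enumerate}
\end{cor}

\begin{proof}
1. The subfactors of the amplifications of $\Rc$ are injective. Those of the amplifications of $\VN(\F_2)$ are solid \cite{Oza2}, whereas $\VN(\F_2 \times \F_2)$ is not. The amplifications of the first three factors have the Haagerup property, so they contain no $\mathrm{II}_1$ factor with property (T) \cite{CoJ}. We conclude with Theorem \ref{thm-factors}.

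2. If $M \preceq N$ then $M$ embeds into $N \otvn N^\op \otvn \Rc$. So a universal space would give a separable universal $\mathrm{II}_1$ factor, which does not exist \cite{Oza3}. If there were only countably many classes, an infinite tensor product would provide a universal space.
\end{proof}

\subsection{Approximately finite-dimensional algebras and $\QWEP$}
\label{sec-QWEP}

In the next lemma, $(\mathcal{P})$ denotes either approximate finite-dimensionality or $\QWEP$.

\begin{lemma}
\label{lem-reduction}
Let $M$ be a semifinite von Neumann algebra without $(\mathcal{P})$. There is a tracial algebra $M_0$ of type $\mathrm{II}_1$ with separable predual such that $\L^p(M_0)$ embeds isometrically into $\L^p(M)$ for every $p$, and such that \eqref{eq-conclusion} fails for $M_0$ and every $N$ with $(\mathcal{P})$.
\end{lemma}

\begin{proof}
We use the permanence properties of Section \ref{sec-Lp}. Some corner of $M$ of finite trace fails $(\mathcal{P})$, hence so does one of its countably generated subalgebras $M_1$. Let $z$ be the sum of a maximal orthogonal family of central projections $z_i$ of $M_1$ such that $z_iM_1$ has $(\mathcal{P})$. Then $M_0=(1-z)M_1$ is nonzero and has no nonzero direct summand with $(\mathcal{P})$. In particular, it is of type $\mathrm{II}_1$. If $N$ has $(\mathcal{P})$, the range of a homomorphism as in \eqref{eq-conclusion} has $(\mathcal{P})$ and is isomorphic to a nonzero direct summand of $M_0$, which is impossible.
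\end{proof}

\begin{thm}
\label{thm-AFD}
Let $M$ be a semifinite von Neumann algebra and let $N$ be an approximately finite-dimensional von Neumann algebra. Suppose $1 \leq p<\infty$, $p \neq 2$ and that $\L^p(M)$ is isomorphic to a subspace of $\L^p(N)$. If $p<2$, we suppose either that $N$ is tracial, or that $p>1$ and the subspace is complemented. Then $M$ is approximately finite-dimensional.
\end{thm}

\begin{proof}
The complemented case reduces to the case $p>2$ by duality. It remains to combine Theorem \ref{thm-rigidity} and Lemma \ref{lem-reduction}.
\end{proof}

In particular, for any $1 \leq p<\infty$ with $p \neq 2$, a countable discrete group $\Gamma$ is amenable if and only if $\L^p(\VN(\Gamma))$ is isomorphic to a subspace of $\L^p(\Rc)$.

\begin{thm}
\label{thm-QWEP}
Let $M$ be a semifinite von Neumann algebra. Suppose $1 \leq p<\infty$ and $p \neq 2$. The following are equivalent.
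\begin{enumerate}
\item $M$ has $\QWEP$.
\item $\L^p(M)$ is isometric to a subspace of an ultrapower of $S^p$.
\item $\L^p(M)$ is crudely finitely representable in $S^p$, that is, for some constant $K$ each of its finite-dimensional subspaces is $K$-isomorphic to a subspace of $S^p$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication 1. $\Rightarrow$ 2. is proved in \cite{Kir} for $p=1$ and in \cite{Jun2} for $p>1$, and 2. $\Rightarrow$ 3. is standard. Assume 3. By Lemma \ref{lem-reduction}, it suffices to consider an algebra $M$ as in Theorem \ref{thm-rigidity} and to prove \eqref{eq-conclusion} for some $N$ with $\QWEP$.

\smallskip
\noindent\textit{Case 1: $p>2$.} The space $\L^p(M)$ is isomorphic to a subspace of an ultrapower of $S^p$. By \cite{Ray}, this ultrapower is isometric to $\L^p(N)$, where $N$ is the dual of the corresponding ultrapower of $S^1$. This algebra has $\QWEP$, see \cite{Jun2,Oza1}. We apply Theorem \ref{thm-rigidity}.

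\smallskip
\noindent\textit{Case 2: $p<2$.} To reach a tracial algebra, we use $p$-stable variables, an idea of \cite{Jun1}. Write $A$ as an increasing union of finite-dimensional subspaces $E_j$. There are linear maps $u_j$ from $E_j$ into matrix algebras $B_j$, equipped with normalized traces, such that $\norm{a}_p \leq \norm{u_j(a)}_p \leq 2K\norm{a}_p$.

Let $(\xi_k)$ be the arrival times of a standard Poisson process on $\Omega$, independent of $(\epsi_k)$. Let $N_j=\L^\infty(\Omega) \otvn B_j^{\otimes\infty}$, and denote by $z^{(k)}$ the copy of $z \in B_j$ in the $k$th factor. We put
$$
J(z) \df \sum_{k \geq 1} \epsi_k\xi_k^{-\frac1p} \ot z^{(k)}, \qquad z \in B_j.
$$
If $z$ is selfadjoint, the $z^{(k)}$ are commuting independent copies of a random variable. By \cite[Section 1.4]{SaT}, the series converges in measure to a symmetric $p$-stable variable of scale $c_p\norm{z}_p$. So $J$ is a well-defined linear map which commutes with real and imaginary parts. Consequently, there are constants $C,\gamma>0$, depending only on $p$, such that
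\begin{equation}
\label{eq-stable}
\mu_t(J(z)) \leq Ct^{-\frac1p}\norm{z}_p \quad \text{and} \quad \mu_{3\gamma}(J(z)) \geq \gamma\norm{z}_p, \qquad z \in B_j,\ t>0.
\end{equation}

Theorem \ref{thm-GT}, applied to $u_j$ on $(E_j,\norm{\cdot}_2)$, gives $D_j \in B_j$. We can choose $\lambda$ with $\tau(D_j^\rho) \leq \gamma\lambda$ for all $j$. Let $f_j$ be the infimum over $k$ of the projections $1_{[0,\lambda\xi_k]}(D_j^\rho)^{(k)}$ of $N_j$. Since $\sum_k \E\phi(\xi_k)=\int_0^\infty \phi(t) \d t$ for $\phi \geq 0$, we have $\tau(1-f_j) \leq \tau(D_j^\rho)/\lambda \leq \gamma$. By orthogonality of the signs, we also have for any $b \in B_j$
$$
\big\|J(bD_j^{\frac12})f_j\big\|_2^2 \leq \int_0^\infty t^{-\frac2p}\,\tau\big(b^*b\,D_j1_{[0,\lambda t]}(D_j^\rho)\big) \d t \leq \rho\lambda^{\frac1\rho}\norm{b}_2^2,
$$
and similarly for $f_jJ(D_j^{1/2}c)$. By \eqref{eq-GT}, the maps $\tilde{u}_j(a) \df f_jJ(u_j(a))f_j$ are uniformly bounded from $(E_j,\norm{\cdot}_2)$ into $\L^2(N_j)$.

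On a bounded subset of $\L^2$, smallness in measure implies smallness in $\L^1$. Hence the first part of \eqref{eq-stable} and the inequality $\norm{a}_p \leq \norm{a}_1^{1/\rho}\norm{a}_2^{1-1/\rho}$ show that $\tilde{u}_j$ satisfies the first assumption of Proposition \ref{prop-L2} on $E_j$, with constants independent of $j$. The second part of \eqref{eq-stable} and \eqref{eq-compression} give $\norm{\tilde{u}_j(g)}_1 \geq \gamma^2$ for $g \in G \cap E_j$.

Let $N$ be the tracial ultraproduct of the injective algebras $N_j$ along a free ultrafilter $\mathcal{U}$. It has $\QWEP$. For $a \in A$, define $u(a) \in \L^2(N)$ by $\tau(u(a)z)=\lim_{\mathcal{U}} \tau(\tilde{u}_j(a)z_j)$ for $z=(z_j) \in N$. Then $u$ extends to a bounded map $\L^2(M) \to \L^2(N)$, and $\norm{u(a)}_1=\lim_{\mathcal{U}}\norm{\tilde{u}_j(a)}_1$ for $a \in A$. By density of $G$, both assumptions of Proposition \ref{prop-L2} hold, and we obtain \eqref{eq-conclusion}.
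\end{proof}

By \cite{JNVWY} and \cite{Kir}, there is a $\mathrm{II}_1$ factor with separable predual which does not have $\QWEP$. So the failure of the Connes embedding problem persists at the level of isomorphic Banach space theory.

\begin{cor}
There exists a $\mathrm{II}_1$ factor $M$ with separable predual such that, for any $1 \leq p<\infty$ with $p \neq 2$, the space $\L^p(M)$ is not isomorphic to a subspace of $\L^p(N)$ for any von Neumann algebra $N$ with $\QWEP$.
\end{cor}

\begin{proof}
The implication 1. $\Rightarrow$ 2. of Theorem \ref{thm-QWEP} holds for all von Neumann algebras \cite{Kir,Jun2}. So such an embedding would make $\L^p(M)$ crudely finitely representable in $S^p$.
\end{proof}

\begin{remark}
We use the trace of $M$ in an essential way, and we do not know if Theorems \ref{thm-AFD} and \ref{thm-QWEP} hold when $M$ is of type $\mathrm{III}$. We also do not know if $\L^p(M)$ is isomorphic to $\ell^p(\L^p(M))$ for every $\mathrm{II}_1$ factor $M$. A positive answer would remove the additional assumption in Theorem \ref{thm-classification}.
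\end{remark}

\end{document}
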